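\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\dal}{\square}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\I}{{\rm i}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\begin{document}
\title{Global Existence and Blow-up for Coupled Systems of Wave and Klein-Gordon Equations with the Null Condition in Three Space Dimensions}
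\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study small solutions of quasi-linear systems of wave and Klein-Gordon equations in three space dimensions. The null condition is imposed only on the self-interaction of the wave components in the wave equations. We prove global existence, with the linear decay rates, under a condition on the resonant interactions which is much weaker than that of Katayama. Without any such condition the lifespan is at least $\exp(c\ve^{-2})$, and this is optimal: we give a quadratic system whose solutions blow up before $\exp(C\ve^{-2})$. For one wave and one Klein-Gordon equation we find a necessary and sufficient condition for stability with the linear decay rates.
\end{abstract}

\section{Introduction}
This paper concerns the system
\begin{equation}\label{sys}
(\dal+m_i^2)u_i=F_i(u,\pa u,\pa_x\pa u),\quad 1\le i\le N,
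\end{equation}
for real-valued functions on $(0,\infty)\times\R^3$, with the data
\begin{equation}\label{data}
u(0,x)=\ve f(x),\quad \pa_tu(0,x)=\ve g(x),\qquad f,g\in{\mathcal S}(\R^3;\R^N).
\end{equation}
Here $\dal=\pa_t^2-\Delta$, $\pa=(\pa_0,\dots,\pa_3)$, $\pa_0=\pa_t$, and $\ve>0$ is small. Throughout, $F$ is smooth, vanishes to second order at the origin, and has the symmetric quasi-linear form
\begin{equation}\label{ql}
F_i=\sum_{j=1}^N\sum_{k=1}^3\sum_{a=0}^3\gamma^{ij}_{ka}(u,\pa u)\pa_k\pa_au_j+F^0_i(u,\pa u),
\end{equation}
with $\gamma^{ij}_{ka}=\gamma^{ji}_{ka}$ and $\gamma^{ij}_{kl}=\gamma^{ij}_{lk}$. We suppose that $m_i>0$ for $i\le N_1$ and $m_i=0$ for the remaining $N_2$ indices, where $N_1,N_2\ge1$. Accordingly we write $u=(v,w)$, $F=(F_v,F_w)$ and $M={\rm diag}(m_1,\dots,m_{N_1})$. We also write
$$F=F^{\rm(K)}+F^{\rm(KW)}+F^{\rm(W)}+F^{\rm(H)}.$$
The first three terms are respectively quadratic in $v$, bilinear in $(v,w)$ and quadratic in $w$, derivatives included, and $F^{\rm(H)}$ vanishes to third order.

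Small solutions of Klein-Gordon systems are global (Klainerman \cite{Kl85}, Shatah \cite{Sh}). Small solutions of wave equations may blow up (John \cite{Jo}), but are global under the null condition (Klainerman \cite{Kl86}, Christodoulou \cite{Ch}). For \eqref{sys} this condition takes the following form.
\begin{itemize}
\item[(a)] Each component of $F_w^{\rm(W)}$ is a linear combination of the null forms $Q_0(\pa^\alpha w_j,\pa^\beta w_k)$ and $Q_{ab}(\pa^\alpha w_j,\pa^\beta w_k)$ with $|\alpha|,|\beta|\le1$.
\end{itemize}
Here $Q_0(\phi,\psi)=\pa_t\phi\,\pa_t\psi-\nabla\phi\cdot\nabla\psi$ and $Q_{ab}(\phi,\psi)=\pa_a\phi\,\pa_b\psi-\pa_b\phi\,\pa_a\psi$. Extending work of Bachelot \cite{Ba}, Georgiev \cite{Ge90} and Tsutsumi \cite{Ts}, Katayama \cite{Ka12} proved global existence under (a) and a second condition, which implies the following one.
\begin{itemize}
\item[(b)] For each $k$, either $w_k$ does not appear undifferentiated in the quadratic part of $F$, or the right-hand side of the equation for $w_k$ is a divergence $\sum_a\pa_a\{{\mathcal G}_{k,a}(u,\pa u)\}$.
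\end{itemize}
He later relaxed his second condition for compactly supported data \cite{Ka18}. LeFloch and Ma \cite[Section 1.2]{LM14} raised the possibility that terms such as $wv$ and $w\pa v$ cause blow-up. Several particular systems violating (b) have since been shown to have global solutions. The coupling $w\pa^2v$ in a model of the Einstein-Klein-Gordon equations was treated by LeFloch-Ma \cite{LM16}, Wang \cite{Wa} and Ionescu-Pausader \cite{IP}, and the coupling $wv$ by Dong-Wyatt \cite{DW} and Zhang \cite{Zh}. For compactly supported data, Dong \cite{Do} allowed $w\pa v$ in both equations when $F^{\rm(K)}=F^{\rm(W)}=0$. Most recently Ma and Zhang \cite{MZ} treated $(\dal+m^2)v=w\pa_tv$, $\dal w=F_w^{\rm(K)}(v,\pa v)$ with compactly supported data, under a sign condition which makes the coupling a damping.

Our purpose is to find out what is needed besides (a). We give one condition that covers the theorem of \cite{Ka12} and the particular systems just listed. We show that (a) alone does not give global existence, and we determine the lifespan that it does give. For $N=2$ we obtain a complete stability criterion.

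\section{The Main Results and Examples}
For small $\ve$, \eqref{sys}--\eqref{data} has a unique local solution in $C^\infty([0,T];{\mathcal S})$. It continues as long as $\sum_{|\alpha|\le2}\|\pa^\alpha u(t)\|_{L^\infty}$ stays small (see \cite[Chapter 6]{Ho}; rapid decrease is propagated by the energy inequality with polynomial weights). Let $T_\ve$ be its lifespan. Put $r=|x|$, $\tau=1+t+r$ and $\|f\|_J=\sum_{|\alpha|\le J}\sup\,(1+r)^J|\pa_x^\alpha f|$.

\begin{definition}
The system \eqref{sys} is stable if there are $J$, $\ve_0$, $C_0$ such that, whenever $\|f\|_J+\|g\|_J\le1$ and $0<\ve\le\ve_0$, we have $T_\ve=\infty$ and
\begin{equation}\label{stable}
\sum_{|\alpha|\le2}\bigl(\tau^{3/2}|\pa^\alpha v|+\tau|\pa^\alpha w|\bigr)\le C_0\ve\quad\text{on }[0,\infty)\times\R^3.
\end{equation}
\end{definition}

Let $\Hy=\{X\in\R^4: X_0^2-X_1^2-X_2^2-X_3^2=1,\ X_0>0\}$. For $X\in\Hy$, $Y\in\C^{N_1}$ and $\zeta\in\R^{N_2}$ we extract three quantities from $F$.
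\begin{itemize}
\item $q(X,Y)\in\R^{N_2}$ is the space-time mean value of $F_w^{\rm(K)}$ on the plane wave $v_j=2\re\bigl(Y_je^{\I m_j(X_0t+X_1x_1+X_2x_2+X_3x_3)}\bigr)$.
\item $p(\zeta)\in\R^{N_2}$ is the cubic Taylor part, in $\zeta$, of the value of $F_w$ on the constant function $v=M^{-2}F_v^{\rm(W)}(\zeta,0,0)$, $w=\zeta$.
\item For $i\le N_1$, write the terms of $F_i^{\rm(KW)}$ in which $w$ is not differentiated as $\sum_jP_{ij}(w,\pa)v_j$. The $N_1\times N_1$ matrix $B(X,\zeta)$ is given by
$$B_{ij}(X,\zeta)=\frac{P_{ij}(\zeta,\I m_jX)}{2\I m_i}\ \text{ if }m_i=m_j,\qquad B_{ij}(X,\zeta)=0\ \text{ otherwise}.$$
\end{itemize}
Inside the light cone $q$ and $p$ will be the effective sources of $w$, and $B$ will govern the amplitude of $v$. Let $\cC\subset\R^{N_2}$ be the smallest closed convex cone that contains all values of $q$ and satisfies $p(\cC)\subset\cC$. We replace (b) by the following condition.
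\begin{itemize}
\item[(c)] There are $C>0$ and an integer $\ell\ge0$ such that
$$\bigl|e^{B(X,\zeta^1)}\cdots e^{B(X,\zeta^n)}\bigr|\le CX_0^\ell\quad\text{for all }X\in\Hy,\ n\ge1,\ \zeta^1,\dots,\zeta^n\in\cC.$$
\end{itemize}
For instance, (c) holds if $\re\langle B(X,\zeta)Y,Y\rangle\le0$ for all $X$, $Y$ and $\zeta\in\cC$.

\begin{theorem}\label{T1}
If {\rm(a)} and {\rm(c)} hold, then \eqref{sys} is stable. In particular, for any $f,g\in{\mathcal S}$ the solution is global for small $\ve$.
\end{theorem}

\begin{theorem}\label{T2}
{\rm(i)} If {\rm(a)} holds and $f,g\in{\mathcal S}$, there is $c>0$ such that $T_\ve\ge\exp(c\ve^{-2})$ for small $\ve$.

{\rm(ii)} There are a semilinear system with $F^{\rm(W)}=F^{\rm(H)}=0$, data $f,g\in C_0^\infty$, and $C>0$ such that $T_\ve\le\exp(C\ve^{-2})$ for small $\ve$.
\end{theorem}

When $N_1=N_2=1$ we write $q(X,Y)=q(X)|Y|^2$ and $\re B(X,\zeta)=b(X)\zeta$. Then $b$ is a linear form. A product of two derivatives of $v$ of odd total order has mean value zero, so $q$ is the restriction of a quadratic form to $\Hy$.

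\begin{theorem}\label{T3}
Let $N_1=N_2=1$ and assume {\rm(a)}. Then \eqref{sys} is stable if and only if
\begin{equation}\label{sign}
b(X)\,q(X')\le0\quad\text{for all }X,X'\in\Hy.
\end{equation}
\end{theorem}

When \eqref{sign} fails we disprove stability, but we do not prove blow-up. For larger systems we do not claim that (c) is necessary, and we have not compared (c) with the condition of \cite{Ka18}. We also use many more derivatives of the data than the papers on particular systems.

Several of our tools come from earlier work. The quadratic changes of unknowns follow \cite{Sh,Ts,Ka12,DW}, and the $L^2$ estimate for divergences follows \cite{Ka12}. Integration along rays goes back to \cite{Kl85}; we use it, and the grading by the number of Lorentz fields, as in \cite{LM16}. The sign of the wave component was exploited in \cite{MZ}, and the interior asymptotics of model systems were described by Chen-Lindblad \cite{CL}. The main additions here are the top order estimate for the general system, the cone $\cC$, and the arguments of Sections \ref{S6} and \ref{S7}.

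\begin{example}[Katayama's condition]\normalfont
Assume (b). A divergence has mean value zero on plane waves and vanishes on constants. So if the equation for $w_k$ is in divergence form, then $q_k=p_k=0$, and $\zeta_k=0$ on $\cC$. The matrix $B$ does not depend on the other $\zeta_k$. Hence $B=0$ on $\cC$, and Theorem \ref{T1} contains the main theorem of \cite{Ka12}.
\end{example}

\begin{example}[Self-adjoint couplings]\normalfont
Suppose that $P_{ij}(\zeta,\pa)=P_{ji}(\zeta,-\pa)$ whenever $m_i=m_j$. Then $B$ is skew-Hermitian, and (c) holds for every $F_w$. In particular, if the positive masses are distinct, every system with (a) is stable provided that no term $w_k\pa_av_i$ occurs in the equation for $v_i$ itself. This covers the model systems of \cite{LM16,Wa,IP,DW,Zh}. (A term $w\pa_t^2v$ is put in the form \eqref{ql} by solving for $\pa_t^2v$.)
\end{example}

\begin{example}[Two components]\normalfont
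For
$$(\dal+m^2)v=w\sum_ac^a\pa_av,\qquad \dal w=\sum_{a,b}R^{ab}\pa_av\,\pa_bv+R_0v^2$$
we have $b=\frac12\sum c^aX_a$ and $q=2(m^2\sum R^{ab}X_aX_b+R_0)$. If $(c^a)=(1,0,0,0)$, then \eqref{sign} is the damping condition of \cite{MZ}, which is therefore necessary as well as sufficient for stability. The criterion does not change if we add any terms, allowed by (a) and \eqref{ql}, that leave $b$ and $q$ unchanged. The system of \cite{Do} has $q=0$, so it is stable without a restriction on the support.
\end{example}

\begin{example}[A Dirac-wave system]\normalfont\label{ExD}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and put
$${\sf A}_k=\begin{pmatrix}0&\sigma_k\\ \sigma_k&0\end{pmatrix},\quad {\sf A}_0=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\quad {\sf D}=\sum_{k=1}^3{\sf A}_k\pa_k+\I{\sf A}_0,$$
so that ${\sf D}^2=\Delta-1$. For $\mu\in\R$ and a $\C^4$-valued $\psi$, consider
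\begin{equation}\label{dirac}
(\pa_t+{\sf D})\psi=\mu w\psi,\qquad \dal w=|\psi|^2.
\end{equation}
Applying $\pa_t-{\sf D}$, we get
\begin{equation}\label{dirac2}
(\dal+1)\psi=\mu(\pa_t-{\sf D})(w\psi),\qquad\dal w=|\psi|^2,
\end{equation}
which is of the form \eqref{sys} for $v=(\re\psi,{\rm Im}\,\psi)$. By \eqref{dirac}, the first right-hand side also equals $2\mu w\pa_t\psi+\mu(\pa_tw-\sum{\sf A}_k\pa_kw)\psi-\mu^2w^2\psi$. For this form $\cC=[0,\infty)$ and $B=\mu X_0\zeta I$. Thus small solutions of \eqref{dirac} are global if $\mu\le0$. For $\mu>0$, \eqref{dirac2} is the system in Theorem \ref{T2} (ii).
\end{example}

\section{Preliminary Results}
We raise the indices $a,b,c\in\{0,1,2,3\}$ with ${\rm diag}(1,-1,-1,-1)$ and sum over repeated upper and lower indices. Put $(y_a)=(t,-x)$ and $\Gamma_{ab}=y_a\pa_b-y_b\pa_a$, and let $\Gamma=(\Gamma_{ab})_{a<b}$. The fields $\pa$ and $\Gamma$ commute with $\dal$. Since $[\Gamma,\pa]$ is a combination of $\pa$'s and $[\Gamma,\Gamma]$ of $\Gamma$'s, reordering a product never increases the number of $\Gamma$'s. We set
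$$|\phi|_{s,k}=\sum_{|\alpha|+|\beta|\le s,\ |\beta|\le k}|\pa^\alpha\Gamma^\beta\phi|,\qquad|\phi|_s=|\phi|_{s,s},$$
$$\tau_-=1+|t-r|,\qquad\tau_e=1+\max(r-t,0).$$
Note that $\tau\le2(1+t)\tau_e$. We write $\|\cdot\|$ for the norm of $L^2(\R^3)$, and $\dal^{-1}\Phi$ for the solution of $\dal\phi=\Phi$ with zero data. By Kirchhoff's formula $\dal^{-1}$ is integration against a positive measure. All functions in this section are smooth on $[0,T]\times\R^3$, and the constants do not depend on $T$.

We shall use the Sobolev inequalities (see \cite{Kl87} for the first)
\begin{equation}\label{sob}
r|\phi|\le C\bigl\||\phi|_2\bigr\|,\qquad|\phi|\le C\bigl\||\pa\phi|_1\bigr\|.
\end{equation}

\begin{lemma}\label{L2}
If $\dal\phi=\pa_a\Psi^a+\Psi$, then
$$\|\phi(t)\|\le C\Bigl(\|\phi(0)\|+\|(\pa_t\phi-\Psi^0)(0)\|_{L^{6/5}}+\int_0^t\bigl(\textstyle\sum_a\|\Psi^a\|+\|\Psi\|_{L^{6/5}}\bigr)dt'\Bigr).$$
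\end{lemma}
{\it Proof.} The function $\phi-\pa_a\dal^{-1}\Psi^a-\dal^{-1}\Psi$ is the free wave with data $\phi(0)$ and $(\pa_t\phi-\Psi^0)(0)$. Apply the energy inequality and the embedding $L^{6/5}\subset\dot H^{-1}$. \qed

\begin{lemma}\label{LKG}
Let $m>0$, $0<\lambda<1/4$ and $1\le\theta\le2$. Let $(\dal+m^2)\phi=\Phi$, and $\|\pa_t^j\phi(0)\|_{J}\le1$ for $j\le5$ and a sufficiently large $J$.

{\rm(i)} If $\|\tau|\Phi|_4\|\le(1+t)^\lambda$, then $|\phi|\le C\tau^{-3/2+\lambda}$.

{\rm(ii)} If $|\Phi|_4\le\tau^{-5/2+\lambda}\tau_e^{-\theta}$, then $|\phi|\le C\tau^{-3/2+4\lambda}\tau_e^{-\theta}$.
\end{lemma}
{\it Proof.} Georgiev \cite[Theorem 1]{Ge92} proved that, for a dyadic partition of unity $(\chi_j)_{j\ge0}$ on $[0,\infty)$,
$$\tau^{3/2}|\phi(t,x)|\le C\sum_j\Bigl(\sup_{t'\le t}\chi_j(t')\bigl\|(\tau|\Phi|_4)(t')\bigr\|+\bigl\|(1+r)^{3/2}\chi_j(r)|\phi(0)|_5\bigr\|\Bigr).$$
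This gives (i). For (ii), consider a point with $R=r-t\ge2$. Multiply $\Phi$ and the data by $\chi_R=\chi((r-t)/R)$, where $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[1,\infty)$. This does not change $\phi$ at that point, and $|\chi_R|_s\le C_s$. Moreover
$$\tau|\chi_R\Phi|_4\le CR^{2\lambda-\theta}\tau^{-3/2+\lambda}\tau_e^{-2\lambda}\le CR^{2\lambda-\theta}(1+t)^{2\lambda}\tau^{-3/2-\lambda}.$$
So (i), with $2\lambda$ in place of $\lambda$, gives the result. If $r-t\le2$ no cut-off is needed. \qed

A free wave satisfies (see \cite{As})
\begin{equation}\label{free}
|\phi|\le C\tau^{-1}\tau_-^{-3}\bigl(\|\phi(0)\|_5+\|\pa_t\phi(0)\|_5\bigr).
\end{equation}

\begin{lemma}\label{LW}
{\rm(i)} Let $0<|\mu|<1$ and $\theta\ge0$. If $r|\Phi|\le\tau^{-3/2+\mu}\tau_-^{-1/2}\tau_e^{-\theta}$, then $|\dal^{-1}\Phi|\le C\tau^{-1}\tau_e^{-\theta}\max(\tau^\mu,\tau_-^\mu)$.

{\rm(ii)} Let $\mu\ge0$. If $|\Phi|\le\tau^{-3+\mu}\tau_e^{-2}$, then $|\dal^{-1}\Phi|\le C\tau^{-1+\mu}\tau_e^{-1}$.
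\end{lemma}
{\it Proof.} In the backward light cone of a point, $\tau$ is at most and $\tau_e$ is at least its value at the vertex. So we may take out the factor $\tau_e^{-\theta}$ in (i), and $\tau^\mu\tau_e^{-1}$ in (ii). If $r|\Phi|\le h(t+r,t-r)$, positivity and the formula for radial solutions give
$$|\dal^{-1}\Phi|\le\frac1{4r}\int_{|t-r|}^{t+r}\int_{-\xi}^{t-r}h(\xi,\xi')\,d\xi'\,d\xi.$$
The inner integral is at most $C(1+\xi)^{-1+\mu}$ in (i), and at most $C(1+\xi)^{-2}(\tau_-+\log(1+\xi))$ in (ii). If $r\ge\tau/4$, we integrate these bounds. If $r\le\tau/4$, then $\tau_-\ge\tau/2$, and the $\xi$-interval has length at most $2r$. \qed

\section{Null Forms and Normal Forms}
A derivative $\pa^\alpha\Gamma^\beta Q_{ab}(\phi,\psi)$ is a combination of forms $Q_{a'b'}$ of derivatives of $\phi$ and $\psi$, and $Q_0$ obeys the Leibniz rule for $\pa$ and $\Gamma$.

\begin{lemma}\label{LN}
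{\rm(i)} $|Q_{ab}(\phi,\psi)|\le C\tau^{-1}(|\phi|_1|\pa\psi|+|\pa\phi||\psi|_1)$.

{\rm(ii)} $|\dal\phi|\le C\tau^{-1}\tau_-|\phi|_2$.

{\rm(iii)} Let $0\le\lambda<1$. If $|\phi|_2+\tau|\dal\phi|\le\tau^{-1+\lambda}\tau_e^{-1}$ on $[0,T]\times\R^3$, then $|\pa\phi|\le C\tau^{-1+\lambda}\tau_-^{-1/2}$ there.
\end{lemma}
{\it Proof.} Direct computation gives
\begin{align*}
y_cQ_{ab}(\phi,\psi)&=\Gamma_{ca}\phi\,\pa_b\psi-\Gamma_{cb}\phi\,\pa_a\psi+\pa_c\phi\,\Gamma_{ab}\psi,\\
(t^2-r^2)\pa_a\pa_b\phi&=y_ay_b\dal\phi+y_a\Gamma_{cb}\pa^c\phi+y^c\Gamma_{ca}\pa_b\phi.
\end{align*}
The first identity gives (i). The second, with $a=b=0$, gives (ii) if $\tau\le4t$. Otherwise $\tau_-\ge\tau/2$ and (ii) is trivial. The second identity also gives $\tau_-|\pa^2\phi|\le C(|\phi|_2+\tau|\dal\phi|)$. If $t-r\ge1$, apply Taylor's formula on the segment of length $(t-r)^{1/2}/2$ that leaves $(t,x)$ in the direction $-\pa_a$; this gives (iii). If $t-r\le1$, use $\tau_-\le2\tau_e$. \qed

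We now remove from the equations all the terms $Q_0$ involving $w$.

\begin{lemma}\label{LNF}
Assume {\rm(a)}. There are quadratic forms $\Pi_v$ in $(\pa^\alpha w)_{|\alpha|\le3}$ and $\Pi_w$ in $(\pa^\alpha u)_{|\alpha|\le3}$ such that, for any solution of \eqref{sys}, $\wt v=v-\Pi_v$ and $\wt w=w-\Pi_w$ satisfy
\begin{align}
(\dal+M^2)\wt v&=F_v^{\rm(K)}+F_v^{\rm(KW)}+{\mathcal N}_v+{\mathcal R}_v,\label{nfv}\\
\dal\wt w&=F_w^{\rm(K)}+p(w)+{\mathcal N}_w+{\mathcal R}_w.\label{nfw}
\end{align}
Here ${\mathcal N}_v,{\mathcal N}_w$ are combinations of $Q_{ab}(\pa^\alpha w_j,\pa^\beta u_k)$ with $|\alpha|,|\beta|\le3$, and ${\mathcal R}_v,{\mathcal R}_w$ are smooth functions of $(\pa^\alpha u)_{|\alpha|\le5}$ vanishing to third order. Each cubic monomial of ${\mathcal R}_w$ contains a component of $v$ or a differentiated factor.
\end{lemma}
{\it Proof.} Let $\phi=\pa^\alpha w_j$ and $\psi=\pa^\beta u_k$ with $|\alpha|,|\beta|\le2$, and put $m=m_k$. Write $\equiv$ for equality modulo terms admissible in ${\mathcal N}_w+{\mathcal R}_w$. We have
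\begin{equation}\label{prod}
(\dal+m^2)(\phi\psi)=2Q_0(\phi,\psi)+\psi\,\pa^\alpha F_{N_1+j}+\phi\,\pa^\beta F_k.
\end{equation}
Since $Q_0(\pa_b\phi,\psi')=\sum_aQ_{ba}(\pa^a\phi,\psi')+\dal\phi\,\pa_b\psi'$ for any $\psi'$, we also have
$$(\dal+m^2)Q_0(\phi,\psi)\equiv2Q_0(\pa_b\phi,\pa^b\psi)\equiv0.$$
A monomial $\phi\psi$ of $F_i^{\rm(W)}$ with $i\le N_1$ is therefore removed by putting $m_i^{-2}\phi\psi-2m_i^{-4}Q_0(\phi,\psi)$ into $\Pi_v$. A term $Q_0(\phi,\psi)$ of $F_w^{\rm(W)}$ is removed by putting $\phi\psi/2$ into $\Pi_w$. The resulting cubic terms are admissible, because by (a) all monomials of $F_w^{\rm(W)}$ have differentiated factors.

For a monomial $\phi\psi$ of $F_w^{\rm(KW)}$ we have $m>0$, and
$$\phi\psi-\dal\bigl(-m^{-2}\phi\psi-2m^{-4}Q_0(\phi,\psi)\bigr)\equiv m^{-2}\phi\,\pa^\beta F_k.$$
The right-hand side is $\equiv m_k^{-2}w_jF_k^{\rm(W)}(w,0,0)$ if $\alpha=\beta=0$, and $\equiv0$ otherwise. These terms and the cubic monomials in $w$ of $F_w^{\rm(H)}$ add up to $p(w)$. \qed

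\section{Proof of Theorems \ref{T1} and \ref{T2} (i)}\label{S5}
Assume (a). Let $\ell$ be as in (c), or $\ell=0$ if (c) is not assumed, and put $\sigma=\ell+80$. We first fix $\kappa>0$ small in terms of $\sigma$, and then $\delta>0$ small in terms of $\kappa$. The letter $\lambda$ stands for a positive multiple of $\delta$, with a factor depending only on $\sigma$. It increases finitely many times, and we take $\delta$ so small that always $\delta\le\lambda\le\kappa/8$. We suppose that $\|f\|_J+\|g\|_J\le1$ with $J$ large. For $T<T_\ve$ define
$${\mathcal B}(T)=\max_{0\le k\le\sigma}\ \sup_{[0,T]\times\R^3}\tau^{-k\delta}\tau_e\bigl(\tau^{3/2}|v|_{\sigma,k}+\tau|w|_{\sigma,k}\bigr).$$
This is continuous in $T$, and ${\mathcal B}(0)\le C\ve$.

In $\{r<t\}$ we use the coordinates $\rho=\sqrt{t^2-r^2}$ and $X=\pa\rho=(t,-x)/\rho\in\Hy$. Put $\rho_0(X)=X_0^{1/\kappa}$ and
$$\cD=\{r<t\le T:\ \rho\ge\rho_0(X)\}.$$
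In $\cD$ we have
\begin{equation}\label{geo}
t=\rho X_0\le\tau\le3t,\quad X_0\le\rho^\kappa,\quad\tau_-\ge\rho^{1-\kappa}/2,\quad\tau_-/\tau\le2X_0^{-2}.
\end{equation}

\begin{proposition}\label{boot}
There is $C_1$ with the following property. Let $A,\Lambda\ge1$, let $\ve\le\ve_0(A)$, and suppose that
\begin{equation}\label{BA}
{\mathcal B}(T)\le\eta:=A\ve.
\end{equation}
Let $w^*$ be continuous on $\cD$, and let ${\mathcal U}(\rho,\rho';X)$ be the propagator of $\pa_\rho Y=B(X,w^*)Y$. If, in $\cD$,
\begin{equation}\label{hyp}
|w-w^*|\le\Lambda\ve\tau^{-1}\tau_-^{-\kappa},\qquad|{\mathcal U}(\rho,\rho';X)|\le\Lambda X_0^\ell(\rho')^\delta\quad(\rho\ge\rho'),
\end{equation}
then ${\mathcal B}(T)\le C_1\Lambda^2\ve$.
\end{proposition}

Steps 1--5 below use only \eqref{BA}, and the later sections rely on them too. The constants $C$ do not depend on $A$, $\Lambda$, $\ve$ or $T$. We take $\ve$ so small that $A^3\ve\le1$ and that $\eta$ is as small as we need.

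\medskip
{\it Step 1: Energy Estimate.}
Put $K=2\sigma-20$ and
\begin{align*}
D_1&=\sum_{|\alpha|+|\beta|\le K}(1+t)^{-|\beta|\delta}\bigl(|\pa\,\pa^\alpha\Gamma^\beta u|+|\pa^\alpha\Gamma^\beta v|\bigr),\\
D_0&=\sum_{|\beta|\le K}(1+t)^{-|\beta|\delta}|\Gamma^\beta w|,\\
\cE&=\sup_{0\le t\le T}(1+t)^{-\delta}\bigl(\|D_1\|+(1+t)^{-1/2}\|D_0\|\bigr).
\end{align*}
We shall prove that
\begin{equation}\label{energy}
\cE\le C\ve.
\end{equation}
We write $O_k(\Psi)$ for a function bounded by $C\eta\tau^{k\delta}\Psi$, and ${\rm div}\,O_k(\Psi)$ for the space-time divergence of a vector field with this bound.

Let $Z=\pa^\alpha\Gamma^\beta$ with $|\alpha|+|\beta|\le K$ and $|\beta|=k$. Each term of $ZF$ is a bounded function times a product of at least two factors $\pa^{\alpha'}\Gamma^{\beta'}u_j$, and of at least three if it comes from $F^{\rm(H)}$. Together the factors contain at most $k$ fields $\Gamma$. All but one of them have order at most $K/2+2=\sigma-8$. We call these low; \eqref{BA} applies to them even after four more differentiations. The remaining factor is bounded by $\tau^{|\beta'|\delta}D_0$ if it is $\Gamma^{\beta'}w_j$. Otherwise it is bounded by $C\tau^{|\beta'|\delta}D_1$, unless it has order $K+2$. Hence
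\begin{equation}\label{ZF}
ZF_i=\sum\gamma^{ij}_{la}\pa_l\pa_aZu_j+S_i+O_k(\tau^{-1}D_1+\tau^{-3/2}D_0).
\end{equation}
Here $S_i$ is a combination of products $\phi W$, where $W=\Gamma^{\beta'}w_j$ and $\phi$ is a low factor coming from $w$. By (a), $S_i=0$ for $i>N_1$. Note that $|\gamma|+|\pa\gamma|\le C\eta\tau^{-1}$.

We need one identity for mixed products. Let $\phi$ be a low factor, and let $U$ be $\pa^{\alpha'}\Gamma^{\beta'}v_j$ or $\Gamma^{\beta'}w_j$, of order at most $K$. Suppose that one of $\phi,U$ comes from $v$ and the other from $w$, and that together they contain at most $k'\le2K$ fields $\Gamma$. Then, for $|\alpha''|\le2$,
\begin{equation}\label{mixed}
\phi\,\pa^{\alpha''}U={\rm div}\,O_{k'}(\tau^{-1}D_1+\tau^{-3/2}D_0)+O_{k'}\bigl(\tau^{-2}(D_1+D_0)\bigr).
\end{equation}
To see this, first move $\pa^{\alpha''}$ onto $\phi$, which produces an admissible divergence. Call the two resulting factors $\phi_1$ (from $w$) and $\phi_2$ (from $v$, with mass $m$). Then
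$$m^2\phi_1\phi_2=\pa^a(\phi_2\pa_a\phi_1-\phi_1\pa_a\phi_2)+\phi_1(\dal+m^2)\phi_2-\phi_2\dal\phi_1.$$
The divergence is admissible. When the operator falls on the low factor we use \eqref{sys} and \eqref{BA}. When it falls on $U$ we use \eqref{ZF}, and take $\pa_l$ out of the principal term. This proves \eqref{mixed}.

Now multiply the equation for $Zu_i$ by $\pa_tZu_i$, sum over $i$, and integrate. By the symmetry of $\gamma$ we obtain the usual energy identity, with an energy equivalent to $\|\pa Zu\|^2+\|Zv\|^2$. Apart from the terms $S_i$, its time derivative is bounded by
\begin{equation}\label{rate}
C\eta\cE^2(1+t)^{-1+2(k+1)\delta}.
\end{equation}
A term of $S_i$ contributes $\int W\phi\,\pa_tZv_i\,dx$. By \eqref{mixed}, $\phi\,\pa_tZv_i=\pa_a\Psi^a+\Psi$, and so this contribution equals
$$\frac d{dt}\int W\Psi^0dx+\int(W\Psi-\Psi^a\pa_aW)\,dx.$$
The last integral is bounded by \eqref{rate}, and $\int|W\Psi^0|dx\le C\eta\cE^2$. Therefore
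\begin{equation}\label{en1}
\|\pa Zu\|^2+\|Zv\|^2\le C(\ve^2+\eta\cE^2)(1+t)^{2(k+1)\delta}.
\end{equation}

To estimate $D_0$, we show that for $|\beta|=k\le K$
$$\dal\Gamma^\beta w={\rm div}\,O_k\bigl(\tau^{-1}(D_1+D_0)\bigr)+O_k(\tau^{-3/2}D_1+\tau^{-2}D_0).$$
For the terms from $F_w^{\rm(K)}$ and $F_w^{\rm(H)}$ it suffices to take one derivative out of a factor of order $K+2$, if there is one. The terms from $F_w^{\rm(KW)}$ are covered by \eqref{mixed}. Those from $F_w^{\rm(W)}$ are null forms in a low factor $\phi$ and some $U=\pa^{\alpha'}\Gamma^{\beta'}w_j$ with $|\alpha'|\le1$. For them we use
$$Q_{ab}(\phi,U)=\pa_b(U\pa_a\phi)-\pa_a(U\pa_b\phi),\qquad Q_0(\phi,U)=\pa^a(U\pa_a\phi)-U\dal\phi.$$
Since $\|\tau^{-\mu}\|_{L^3}\le C(1+t)^{1-\mu}$ for $\mu>1$, Lemma \ref{L2} and H\"older's inequality give
$$\|\Gamma^\beta w\|\le C(\ve+\eta\cE)(1+t)^{1/2+(k+1)\delta}.$$
With \eqref{en1} this yields $\cE^2\le C\ve^2+C\eta\cE^2$, and \eqref{energy} follows.

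\medskip
{\it Step 2: Decay Estimates with a Small Loss.}
From \eqref{energy} and \eqref{sob},
\begin{equation}\label{crude}
|u|_{K-2}+r\bigl(|v|_{K-2}+|\pa u|_{K-2}\bigr)+\tau^{-1/2}r|w|_{K-2}\le C\ve\tau^\lambda.
\end{equation}
By Lemma \ref{LNF}, Lemma \ref{LN} (i) and \eqref{BA}, for $s\le K-5$ we have
\begin{equation}\label{tame}
\begin{aligned}
|(\dal+M^2)\wt v|_s+\tau^{1/2}|\dal\wt w|_s&\le C\eta\tau^{\lambda}\tau_e^{-1}\bigl(\tau^{-1}|v|_{s+5}+\tau^{-3/2}|w|_{s+5}\bigr),\\
|v-\wt v|_s+|w-\wt w|_s&\le C\eta\tau^{-1+\lambda}\tau_e^{-1}|u|_{s+3}.
\end{aligned}
\end{equation}
So $\|\tau|(\dal+M^2)\wt v|_{K-5}\|\le C\ve(1+t)^\lambda$ by \eqref{energy}. Lemma \ref{LKG} (i) and \eqref{crude} then give
\begin{equation}\label{v1}
|\wt v|_{K-9}\le C\ve\tau^{-3/2+\lambda},\qquad r|v|_{K-9}\le C\ve\tau^{-1/2+\lambda}.
\end{equation}
Also, \eqref{BA} and Lemma \ref{LN} (iii) give $|\pa u|_{\sigma-2}\le C\eta\tau^{-1+\lambda}\tau_-^{-1/2}$.

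Apply up to $K-11$ fields to the right-hand side of \eqref{nfw}. By these bounds, \eqref{crude} and Lemma \ref{LN} (i), $r$ times each term is at most $C\ve\tau^{-3/2+\lambda}\tau_-^{-1/2}$. The only exceptions are the terms of degree at least three whose high factor is $\Gamma^{\beta'}w_j$. To include them, fix the present $\lambda$ and put
$${\mathcal M}=\max_k\sup\tau^{1-\lambda-k\delta}|w|_{K-11,k}.$$
Counting the fields $\Gamma$ as in Step 1, we find
$$r|\dal\wt w|_{K-11,k}\le C(\ve+\eta{\mathcal M})\tau^{-3/2+\lambda+k\delta}\tau_-^{-1/2}.$$
Lemma \ref{LW} (i), \eqref{free}, \eqref{tame} and \eqref{crude} give ${\mathcal M}\le C\ve+C\eta{\mathcal M}$. Hence ${\mathcal M}\le C\ve$. Using \eqref{v1} and \eqref{tame} again, we obtain
\begin{equation}\label{lossy}
\tau^{3/2}|v|_s+\tau|w|_s\le C\ve\tau^\lambda\tau_e^{-\theta}
\end{equation}
for $(s,\theta)=(K-14,0)$.

If \eqref{lossy} holds for $(s,\theta)$ with $\theta\le1$, it holds for $(s-9,\theta+1)$, by \eqref{tame}, \eqref{free} and Lemmas \ref{LKG} (ii) and \ref{LW} (i). So \eqref{lossy} holds with $\theta=2$ and $s=s_*:=K-32=\sigma+\ell+28$. Lemma \ref{LN} (iii) now gives
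\begin{equation}\label{dw}
|\pa w|_{s_*-2}\le C\ve\tau^{-1+\lambda}\tau_-^{-1/2}.
\end{equation}

\medskip
{\it Step 3: The Klein-Gordon Components near and outside the Light Cone.}
By Lemma \ref{LN} (ii), \eqref{tame} and \eqref{lossy},
$$|\wt v|_s\le C\tau^{-1}\tau_-|\wt v|_{s+2}+C\ve\tau^{-5/2+\lambda}\tau_e^{-2}\qquad(s\le s_*-5).$$
Iterating, we get
\begin{equation}\label{cone}
|\wt v|_s\le C\ve\tau^{-3/2+\lambda}\tau_e^{-2}\bigl((\tau_-/\tau)^j+\tau^{-1}\bigr)\qquad(s+2j\le s_*-3).
\end{equation}
Let $\chi=\chi_0(X_0\rho^{-\kappa})$ for $r<t$, and $\chi=0$ for $r\ge t$. Here $\chi_0$ is smooth and nonnegative, $\chi_0=1$ on $[0,1/2]$, and $\chi_0=0$ on $[3/4,\infty)$. Then $\chi$ is smooth, and for $t\le T$ it is supported in $\cD$. Where $\chi\ne1$ and $r<t$, we have $t\le X_0(2X_0)^{1/\kappa}$, so that $\tau_-/\tau\le C\tau^{-\kappa}$. Where $r\ge t$, we have $\tau_-=\tau_e$. Thus \eqref{cone} with $j=1$ gives
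\begin{equation}\label{out}
|v|_{\sigma+2}\le C\ve\tau^{-3/2-\kappa/2}\tau_e^{-1}\qquad\text{where }\chi\ne1.
\end{equation}

\medskip
{\it Step 4: The Equation for the Amplitude.}
We work in $\cD$. We write $\phi=\cO(\rho^{-\mu})$ if $|\phi|_{\sigma+10}\le C\ve\rho^{-\mu+C_\sigma\kappa}$, with $C_\sigma$ depending only on $\sigma$. By \eqref{geo}, polynomials in $X$ and factors $e^{\I\omega\rho}$ do not affect this notation. Step 2 gives
$$v,\ \pa w=\cO(\rho^{-3/2}),\quad w=\cO(\rho^{-1}),\quad v-\wt v=\cO(\rho^{-2}),\quad(\dal+M^2)\wt v=\cO(\rho^{-5/2}).$$
These bounds hold with ten further derivatives, which covers the differentiations below. We have
$$\pa_a=X_a\pa_\rho+\rho^{-1}X^b\Gamma_{ba},\qquad\dal=\pa_\rho^2+3\rho^{-1}\pa_\rho-\rho^{-2}\Delta_\Hy,$$
where $\Delta_\Hy$ is a quadratic expression in $\Gamma$ with constant coefficients. The fields $\Gamma$ annihilate $\rho$ and commute with $\pa_\rho$. Define the amplitude $Y$ by
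$$z=\rho^{3/2}\wt v,\qquad Y_j=\tfrac12e^{-\I m_j\rho}\bigl(z_j-\I m_j^{-1}\pa_\rho z_j\bigr).$$
Then $z_j=2\re(Y_je^{\I m_j\rho})$, and
\begin{equation}\label{Yeq}
2\I m_je^{\I m_j\rho}\pa_\rho Y_j=\rho^{3/2}(\dal+m_j^2)\wt v_j+\rho^{-2}\bigl(\Delta_\Hy+\tfrac34\bigr)z_j.
\end{equation}
Hence $Y=\cO(1)$ and $\pa Y=\cO(\rho^{-1})$. It follows that
\begin{equation}\label{expand}
\pa^\alpha v_j=2\rho^{-3/2}\re\bigl((\I m_jX)^\alpha Y_je^{\I m_j\rho}\bigr)+\cO(\rho^{-2})\qquad(|\alpha|\le2).
\end{equation}

In \eqref{nfv}, all terms except $\sum_jP_{ij}(w,\pa)v_j$ are $\cO(\rho^{-3})$. Substitute \eqref{expand} into this sum and use \eqref{Yeq}. We find that $\pa_\rho Y-B(X,w)Y$ equals $\cO(\rho^{-3/2})$ plus finitely many terms $e^{\I\omega\rho}h_\omega$. Here $\omega\ne0$ is a constant, $h_\omega=\cO(\rho^{-1})$ and $\pa_\rho h_\omega=\cO(\rho^{-3/2})$. So $\wh Y=Y-\sum(\I\omega)^{-1}e^{\I\omega\rho}h_\omega$ satisfies
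\begin{equation}\label{ODE}
\pa_\rho\wh Y=B(X,w)\wh Y+\cO(\rho^{-3/2}),\qquad\wh Y-Y=\cO(\rho^{-1}).
\end{equation}
The matrix $B$ is linear in $\zeta$ and a polynomial of degree at most two in $X$. Its part of degree two is skew-Hermitian, since $\gamma^{ij}_{ka}=\gamma^{ji}_{ka}$. Therefore
\begin{equation}\label{skew}
|\re\langle B(X,\zeta)Y,Y\rangle|\le CX_0|\zeta||Y|^2.
\end{equation}
Finally, $|\Gamma^\beta Y|\le C\rho^{3/2}X_0|\wt v|_{|\beta|+1}$. So \eqref{cone} and \eqref{geo} give
\begin{equation}\label{Ylossy}
|\Gamma^\beta\wh Y|\le C\ve\rho^\lambda X_0^{|\beta|-\sigma-\ell-8}\qquad(|\beta|\le\sigma).
\end{equation}

\medskip
{\it Step 5: The Wave Components.}
By \eqref{lossy}, \eqref{dw} and Lemmas \ref{LN} (i) and \ref{LNF},
$$|{\mathcal N}_w+{\mathcal R}_w|_\sigma\le C\ve\tau^{-3+\lambda}\tau_-^{-1/2}\tau_e^{-2}.$$
Apply Lemma \ref{LW} (i) with $\mu=-1/4$, together with \eqref{free} and \eqref{tame}. For $Z=\pa^\alpha\Gamma^\beta$ of order at most $\sigma$, we obtain
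\begin{equation}\label{rep}
\bigl|Zw-\dal^{-1}Z\bigl(F_w^{\rm(K)}+p(w)\bigr)\bigr|\le C\ve\tau^{-1}\tau_-^{-1/4}\tau_e^{-1}.
\end{equation}
In particular, by \eqref{BA} and Lemma \ref{LW} (ii),
\begin{equation}\label{wsize}
|w|\le C\ve\tau^{-1}\tau_-^{-1/4}+C\eta^2\tau^{-1}.
\end{equation}

By \eqref{out}, $|(1-\chi)F_w^{\rm(K)}|\le C\ve\tau^{-3-\kappa}$. By \eqref{expand},
$$\chi F_w^{\rm(K)}=\chi\rho^{-3}q(X,Y)+\sum_{\omega\ne0}e^{\I\omega\rho}g_\omega+\cO(\rho^{-7/2}).$$
Here the sum is finite, each $g_\omega$ contains the factor $\chi$, $g_\omega=\cO(\rho^{-3})$, and $\pa g_\omega=\cO(\rho^{-4})$. Thus $e^{\I\omega\rho}g_\omega=-\omega^{-2}\dal(e^{\I\omega\rho}g_\omega)+\cO(\rho^{-4})$. Lemma \ref{LW} (i) with $\mu=-\kappa$ and \eqref{rep} now give
\begin{equation}\label{wmain}
\bigl|w-\dal^{-1}\bigl(\chi\rho^{-3}q(X,Y)+p(w)\bigr)\bigr|\le C\ve\tau^{-1}\tau_-^{-\kappa}.
\end{equation}
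The same case of Lemma \ref{LW}, with \eqref{BA}, shows that for any $\phi$
\begin{equation}\label{contr}
\sup\tau\tau_-^\kappa\bigl|\dal^{-1}(|w|^2\phi)\bigr|\le C\eta^2\sup\tau\tau_-^\kappa|\phi|.
\end{equation}

\medskip
{\it Step 6: Decay Estimates without Loss.}
Now assume \eqref{hyp}. We claim that in $\cD$
\begin{equation}\label{Ysharp}
|\Gamma^\beta\wh Y|\le C\Lambda^2\ve\,t^{k\delta}X_0^{k-\sigma-4}\qquad(|\beta|=k\le\sigma).
\end{equation}
By \eqref{ODE}, \eqref{Ylossy}, \eqref{hyp} and \eqref{geo},
$$|\pa_\rho\wh Y-B(X,w^*)\wh Y|\le C\Lambda\ve\rho^{-1-\kappa/2+\lambda}X_0^{-\sigma-\ell-4}.$$
We apply Duhamel's formula from $\rho=\rho_0(X)$, using \eqref{Ylossy} there and $\rho_0^{\lambda+\delta}\le X_0$. This gives \eqref{Ysharp} for $k=0$.

Let $k\ge1$, and assume \eqref{Ysharp} for all smaller $k$. Apply $\Gamma^\beta$ to \eqref{ODE}. A term with $k'<k$ fields on $\wh Y$ has a coefficient bounded by $CX_0^2\eta\,t^{-1+(k-k')\delta}$, and $X_0^2t^{-1}=X_0\rho^{-1}$. So \eqref{skew} and \eqref{BA} give
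$$\pa_\rho|\Gamma^\beta\wh Y|\le C\eta\rho^{-1}|\Gamma^\beta\wh Y|+C\Lambda^2\ve\rho^{-1}t^{k\delta}X_0^{k-\sigma-4}.$$
As $C\eta\le\delta/2$, Gronwall's inequality and \eqref{Ylossy} at $\rho_0(X)$ prove \eqref{Ysharp}.

Differentiating \eqref{expand} with $\alpha=0$ and using $\pa Y=\cO(\rho^{-1})$, we get in $\cD$
$$|v|_{\sigma+2,k}\le C\rho^{-3/2}\sum_{|\beta|\le k}X_0^{\sigma+2-|\beta|}|\Gamma^\beta\wh Y|+C\ve\rho^{-7/4}\qquad(k\le\sigma).$$
Together with \eqref{Ysharp} and \eqref{out}, this shows that everywhere
$$|v|_{\sigma+2,k}\le C\Lambda^2\ve\tau^{-3/2+k\delta}\tau_e^{-1}.$$
With \eqref{BA} it follows that $|F_w^{\rm(K)}+p(w)|_{\sigma,k}\le C\Lambda^2\ve\tau^{-3+k\delta}\tau_e^{-2}$. Then \eqref{rep} and Lemma \ref{LW} (ii) give $|w|_{\sigma,k}\le C\Lambda^2\ve\tau^{-1+k\delta}\tau_e^{-1}$. Proposition \ref{boot} is proved.

\medskip
{\it Step 7: Conclusion.}
Suppose that \eqref{BA} implies \eqref{hyp} with a constant $\Lambda$ independent of $A$. Choose $A\ge2C_1\Lambda^2$ so large that ${\mathcal B}(0)<A\ve$. Then the continuity argument shows that \eqref{BA} persists and the solution continues. It remains to find $w^*$.

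For Theorem \ref{T2} (i), take $w^*=w$. By \eqref{skew}, \eqref{wsize} and \eqref{geo},
\begin{equation}\label{Ugrow}
|{\mathcal U}|\le\exp\Bigl(C\int X_0|w|\,d\rho\Bigr)\le\exp\bigl(C\ve+C_2A^2\ve^2\log(1+T)\bigr).
\end{equation}
So \eqref{hyp} holds with $\Lambda=e^2$ as long as $\log(1+T)\le(C_2A^2\ve^2)^{-1}$. This proves Theorem \ref{T2} (i).

For Theorem \ref{T1}, let $w^*$ be the point of $\cC$ nearest to $w$. Then $|w^*|\le|w|$, and $|p(w)-p(w^*)|\le C|w|^2|w-w^*|$. The function $\chi\rho^{-3}q(X,Y)+p(w^*)$ takes its values in $\cC$. Since $\dal^{-1}$ is positive, so does its image under $\dal^{-1}$. Thus \eqref{wmain} gives
$$|w-w^*|\le C\ve\tau^{-1}\tau_-^{-\kappa}+C\dal^{-1}\bigl(|w|^2|w-w^*|\bigr).$$
By \eqref{contr}, $|w-w^*|\le C\ve\tau^{-1}\tau_-^{-\kappa}$. The propagator ${\mathcal U}$ is a limit of products of the kind in (c), so $|{\mathcal U}|\le CX_0^\ell$. Hence \eqref{hyp} holds for every $T$, and Theorem \ref{T1} is proved. \qed

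\section{Proof of Theorem \ref{T3}}\label{S6}
Let $d(X,X')$ and $dX$ be the hyperbolic distance and volume on $\Hy$, and put $G(X,X')=(4\pi\sinh d(X,X'))^{-1}$. The Minkowski square of the difference of the points $(\rho,X)$ and $(\rho',X')$ is $\rho^2+\rho'^2-2\rho\rho'\cosh d$. So, for $\Phi$ supported in $\{r<t,\ \rho\ge1\}$, Kirchhoff's formula reads
$$(\dal^{-1}\Phi)(\rho,X)=\rho^{-1}\int_\Hy G(X,X')\,(\rho^3\Phi)(\rho e^{-d},X')\,dX',\qquad d=d(X,X').$$
Integrating in $\rho$, we get
\begin{equation}\label{green}
\int_0^\rho(\dal^{-1}\Phi)(\rho',X)\,d\rho'=\int_\Hy G(X,X')\int_0^{\rho e^{-d}}\rho'^2\Phi(\rho',X')\,d\rho'\,dX'.
\end{equation}
We need the following version of the 3G inequality of potential theory.

\begin{lemma}\label{3G}
$\int_\Hy G(X,X'')(X_0'')^{-2}G(X'',X')\,dX''\le CG(X,X')$.
\end{lemma}
{\it Proof.} Let $\varrho$ be the distance from $X''$ to the geodesic through $X$ and $X'$. The law of sines gives
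$$\sinh d(X,X')\sinh\varrho\le\sinh d(X,X'')\sinh d(X'',X').$$
So it suffices to bound $\int(X_0'')^{-2}(\sinh\varrho)^{-1}dX''$ uniformly. In cylindrical coordinates about the geodesic, $dX''=\sinh\varrho\cosh\varrho\,d\varrho\,ds\,d\vartheta$. We measure $s$ from the projection of $(1,0,0,0)$. Since the projection does not increase distances, $X_0''\ge\cosh s$. This settles the region $\varrho\le1$. For $\varrho\ge1$, Young's inequality bounds the integrand by $(X_0'')^{-9/4}+(\cosh s)^{-3/2}(\sinh\varrho)^{-3}$, and both terms are integrable there. \qed

{\it Step 1: Sufficiency.}
Assume \eqref{sign} and \eqref{BA}. If $b\equiv0$, then (c) holds. Otherwise $q$ does not change sign. Write $p(\zeta)=p_0\zeta^3$, and put
$$w^0=\dal^{-1}\bigl(\chi\rho^{-3}q(X)|Y|^2\bigr),\quad{\mathcal T}\phi=p_0\dal^{-1}(w^2\phi),\quad w^*=\sum_{n\ge0}{\mathcal T}^nw^0.$$
By \eqref{contr} the series converges, and by \eqref{wmain}, $|w-w^*|\le C\ve\tau^{-1}\tau_-^{-\kappa}$. All its terms are supported in $\{r<t,\ \rho\ge1\}$. The function $w^0$ has a constant sign, and $b(X)w^0\le0$.

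Put $I\phi(\rho,X)=\int_0^\rho|\phi(\rho',X)|\,d\rho'$. By \eqref{green} and \eqref{BA},
\begin{align*}
Iw^0(\rho,X)&=\int G(X,X')\,\nu(\rho e^{-d},X')\,dX',\\
I{\mathcal T}\phi(\rho,X)&\le C\eta^2\int G(X,X')(X_0')^{-2}I\phi(\rho e^{-d},X')\,dX',
\end{align*}
where $\nu\ge0$ is nondecreasing in $\rho$. This monotonicity, the triangle inequality and Lemma \ref{3G} give $I{\mathcal T}^nw^0\le(C\eta^2)^nIw^0$ by induction. So the first term of the series determines the sign, and $b(X)\int_0^\rho w^*d\rho'\le0$. Since $|b(X)w^*|\le C\eta/\rho$, we conclude that
$$|{\mathcal U}(\rho,\rho';X)|=\exp\Bigl(b\int_{\rho'}^\rho w^*\Bigr)\le\exp\Bigl(-b\int_1^{\rho'}w^*\Bigr)\le(\rho')^{C\eta}.$$
Thus \eqref{hyp} holds, and the system is stable by Step 7 of Section \ref{S5}.

\medskip
{\it Step 2: A Limit Equation for Stable Systems.}
Assume that the system is stable, with $J$ enlarged if necessary. Fix a closed ball ${\mathcal K}\subset\Hy$. We show that there are $c_1,C_3>0$ with the following property. For any $L>0$ and any $\varphi\in C_0^\infty({\mathcal K})$ with $\|\varphi\|_{C^J}\le c_1$, there is a continuous function $\Theta$ on $[0,L]\times{\mathcal K}$ such that
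\begin{equation}\label{limit}
\begin{gathered}
\Theta(s,X)=\int_0^s\!\!\int_{\mathcal K}G(X,X')q(X')n(s',X')\,dX'ds',\\
n=|\varphi|^2e^{2b\Theta}\le C_3.
\end{gathered}
\end{equation}

Give $w$ zero data, and give $v$ the data of the free solution $\ve v^0$, where
$$v^0=2\re\Bigl(\Bigl(\frac{m_1}{2\pi}\Bigr)^{3/2}\int_\Hy e^{\I m_1(X_0't+X'_1x_1+X'_2x_2+X'_3x_3)}\varphi(X')\,dX'\Bigr).$$
If $c_1$ is small, then $\|f\|_J+\|g\|_J\le1$. At the point $(\rho,X)$ the phase is $m_1\rho\cosh d(X,X')$. By stationary phase, the modulus of the amplitude of $v^0$ tends to $|\varphi(X)|$ as $\rho\to\infty$, locally uniformly in $X$.

Under \eqref{BA}, the estimates \eqref{stable} and \eqref{out} give $|F_w^{\rm(K)}+p(w)|\le C\ve^2\tau^{-3}\tau_e^{-2}$. Hence \eqref{wsize} holds with $\ve^2$ in place of $\eta^2$, and \eqref{Ugrow} holds without the factor $A^2$. By the continuity argument, \eqref{BA} and all the estimates of Section \ref{S5} are then valid for $T=\exp(2L\ve^{-2})$ and small $\ve$, with $A$ and $\Lambda$ depending on $L$. Put
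$$\Theta_\ve(s,X)=\int_0^{\exp(s\ve^{-2})}w(\rho,X)\,d\rho\qquad(0\le s\le L).$$
For $X$ in a compact set, $\int|w|\,d\rho$ over this range is bounded uniformly in $\ve$.

On bounded time intervals, $u/\ve\to(v^0,0)$ with all derivatives as $\ve\to0$. Integrate \eqref{ODE} from a large fixed $\rho_1$. The remainder contributes $O(\ve\rho_1^{-1/4})$. Letting $\ve\to0$ and then $\rho_1\to\infty$, we see that
\begin{equation}\label{amp}
\ve^{-2}|Y(\rho,X)|^2-|\varphi(X)|^2e^{2b(X)\Theta_\ve(\ve^2\log\rho,X)}\to0.
\end{equation}
The convergence is uniform for $\rho_1\le\rho\le\exp(L\ve^{-2})$ and $X$ in a compact set. Also $|Y|\le C_L\ve X_0^{-4}$ in $\cD$, by \eqref{Ysharp}.

Now integrate \eqref{wmain} in $\rho$ and use \eqref{green}. The right-hand side of \eqref{wmain} contributes $O(\ve)$. So does $\dal^{-1}p(w)$, which is $O(\ve^3\tau^{-1})$. Substituting $\rho'=\exp(s'\ve^{-2})$, we get
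$$\Theta_\ve(s,X)=\int_\Hy G(X,X')q(X')\int_0^{(s-\ve^2d)_+}\chi\,\ve^{-2}|Y|^2\,ds'\,dX'+O(\ve).$$
By \eqref{amp} and the bound on $Y$, the function $\Theta_\ve$ satisfies the equation in \eqref{limit} up to an error that tends to zero uniformly on $[0,L]\times{\mathcal K}$. The integrals in that equation are bounded and equicontinuous. So a subsequence of $\Theta_\ve$ converges uniformly to a solution $\Theta$. Finally, \eqref{stable} gives $|Y|\le C\ve+C_L\ve\rho^{-1/4}$ for $X\in{\mathcal K}$, where $C$ depends only on $C_0$, $m_1$ and ${\mathcal K}$. With \eqref{amp} this yields $n\le C_3$.

\medskip
{\it Step 3: Necessity.}
Suppose that the system is stable and \eqref{sign} fails. If $bq>0$ at some point, let ${\mathcal K}$ be a ball on which $bq>0$, and take $\varphi\ne0$. Then \eqref{limit} gives $b\Theta\ge0$, hence $n\ge|\varphi|^2$, hence $b\Theta\ge cs$ on ${\mathcal K}$. For large $L$ this contradicts $n\le C_3$.

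We may therefore assume that $bq\le0$ on $\Hy$. As \eqref{sign} fails, $q\not\equiv0$ and $b$ changes sign. The quadratic form $q$ then vanishes on $\{b=0\}$. So $q=-b\,b_1$, where $b_1$ is a nonzero linear form which is nonnegative, and thus positive, on $\Hy$.

Let ${\mathcal K}$ be the ball of radius $3$ about a point of $\{b=0\}$, and fix an interior point $X^*$ with $b(X^*)>0$. For small $h_1>0$, let $\Sigma$ be the part of the concentric unit ball where $-2h_1\le b\le-h_1$. The mean value of $G(\cdot,X')$ over $\Sigma$ is bounded uniformly in $X'$ and $h_1$, because $1/d$ is locally integrable on surfaces. Take $\varphi=\varphi_1+\varphi_2$ with $\|\varphi_j\|_{C^J}\le c_1/2$, as follows. The function $\varphi_1$ is supported in $\{b<0\}$ and does not vanish on $\Sigma$. The function $\varphi_2$ is supported in the ball of small radius $h$ about $X^*$, and $\varphi_2(X^*)=ch^J$. Put $L=h^{-2}$ and
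$$\nu=q\,1_{\{b<0\}}\int_0^Ln\,ds\ge0,\quad|\nu|=\int\nu\,dX,\quad G\nu=\int G(\cdot,X')\nu(X')\,dX'.$$

Since $q<0$ on the support of $\varphi_2$, we have $\Theta\le G\nu$. So $n\ge|\varphi_1|^2e^{-4h_1G\nu}$ on $\Sigma$. Jensen's inequality gives
$$|\nu|\ge c(h_1)L\exp(-Ch_1|\nu|),$$
with $C$ independent of $h_1$ and $h$. Hence $|\nu|\ge(2Ch_1)^{-1}\log L$ for small $h$. On the other hand $n\le C_3$, so the support of $\varphi_2$ contributes at most $CLh^2=C$ to $|\Theta(L,X^*)|$. Therefore $\Theta(L,X^*)\ge c|\nu|-C$, and
$$n(L,X^*)\ge c\,h^{2J}h^{-c/h_1},$$
with $c>0$ independent of $h_1$ and $h$. Choose $h_1$ small and let $h\to0$. This contradicts $n\le C_3$, and Theorem \ref{T3} is proved. \qed

\section{Proof of Theorem \ref{T2} (ii)}\label{S7}
Consider \eqref{dirac2} with $\mu=1$ and the data
$$\psi=\ve\psi_0,\quad\pa_t\psi=-\ve{\sf D}\psi_0,\quad w=\pa_tw=0,$$
where $\psi_0=(\varphi,0,0,0)$ and $\varphi\ne0$ is smooth, radial and supported in $\{r\le1\}$. The function $(\pa_t+{\sf D})\psi-w\psi$ is annihilated by $\pa_t-{\sf D}$ and vanishes at $t=0$. So \eqref{dirac} holds.

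Let ${\sf e}=(1,0)\in\C^2$, and consider the functions $(\phi_1{\sf e},\ \phi_2\sum x_k\sigma_k{\sf e})$ with radial $\phi_1,\phi_2$. This class is preserved by ${\sf D}$, by radial Fourier multipliers and by multiplication by radial functions. The modulus of such a function is radial. By Picard iteration and uniqueness, $\psi(t)$ belongs to this class. Hence $n=|\psi|^2$ is radial, and it is supported in $\{r\le t+1\}$. With $j_k=\psi^*{\sf A}_k\psi$ we have
\begin{equation}\label{cont}
\pa_tn+\nabla\cdot j=2wn,\qquad|j|\le n,\qquad w=\dal^{-1}n\ge0.
\end{equation}
In particular $E(t)=\int n\,dx$ is nondecreasing, and $E'=2\int wn\,dx$.

\begin{lemma}\label{LB}
There is a universal constant $c>0$ such that
$$E'(t)\ge c\,h^2t^{-3}E(t-2h)^2\qquad(1\le t<T_\ve,\ 0<h\le t/2).$$
\end{lemma}
{\it Proof.} Since $n$ is radial,
$$w(t,x)=\int_0^t\!\!\int k(t-s,|x|,|x'|)\,n(s,x')\,dx'ds,\qquad k(s,r,r')=\frac{1_{\{|r-r'|\le s\le r+r'\}}}{8\pi rr'}.$$
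Put $t_0=t-2h$, and let $\Xi_s$ be the flow, starting at time $t_0$, of the smooth field $j/(n+\nu)$ with a constant $\nu>0$. By \eqref{cont}, $(n+\nu)(s,\Xi_s(x))\det D\Xi_s(x)$ is nondecreasing in $s$. So $\Xi_s$ maps the measure $dm=n(t_0,x)\,dx$ to a measure bounded by $(n(s,x)+\nu)\,dx$ and supported in $\{r\le2t\}$. The functions $r_x(s)=|\Xi_s(x)|$ have Lipschitz constant at most $1$, and for almost every $x$ they do not vanish. As $\int k(s,r,|x'|)\,dx'=s$, we obtain
\begin{equation}\label{pairs}
\int wn\,dx+O(\nu)\ge\iint\Bigl(\int_{t_0}^tk\bigl(t-s,r_x(t),r_{x'}(s)\bigr)ds\Bigr)dm(x)\,dm(x').
\end{equation}

Call a pair $(x,x')$ good if $|r_x(t)-r_{x'}(t-h)|\le h$. For a good pair put $r=r_x(t)$. The function $t-s-|r-r_{x'}(s)|$ is nonincreasing in $s$ and vanishes at some $s_1\in[t-h,t]$. Put $r_1=r_{x'}(s_1)$ and $h_1=\min(r,r_1,h)$. For $s_1-h_1\le s\le s_1$ we have $|r-r_{x'}(s)|\le t-s$ and $r_{x'}(s)\le2r_1$, and
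$$r+r_{x'}(s)-(t-s)\ge r+r_1-|r-r_1|-2h_1\ge0.$$
So the inner integral in \eqref{pairs} is at least $h_1/(16\pi rr_1)\ge h/(64\pi t^2)$.

It remains to count the good pairs. Sort the points $x$ according to the integer parts of $r_x(t)/h$ and $r_x(t-h)/h$. These differ by at most $1$, so there are at most $9t/h$ classes. For $x,x'$ in the same class put $P=r_x(t)-r_{x'}(t-h)$ and $P'=r_{x'}(t)-r_x(t-h)$. Then $|P+P'|\le2h$ and $|P-P'|\le2h$, so $|P|+|P'|\le2h$. Thus $(x,x')$ or $(x',x)$ is good. By the Cauchy-Schwarz inequality the good pairs have measure at least $hE(t_0)^2/(18t)$. Letting $\nu\to0$ in \eqref{pairs}, we obtain the lemma. \qed

Suppose that $t_0\ge1$ and $E(t_0)\ge E_0>0$. We estimate the time by which $E$ reaches $2E_0$, if the solution exists that long. With $h=t/4$, Lemma \ref{LB} gives $E'(t)\ge cE_0^2/t$ for $t\ge2t_0$. So $E\ge2E_0$ at the time $2t_0\exp(C/E_0)$. With $h=\theta t_0$ and $\theta\le1/4$, it gives
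$$E\bigl((1+3\theta)t_0\bigr)\ge E_0+c\theta^3E_0^2.$$
So if $E_0$ exceeds a universal constant, then $E\ge2E_0$ already at the time $(1+CE_0^{-1/3})t_0$.

Start from $t_0=1$ and $E_0=\ve^2\|\psi_0\|^2$, and double repeatedly. We use the first bound for the $O(\log(1/\ve))$ steps needed to reach that constant, and the second bound afterwards. The increments of $\log t$ add up to at most
$$C\log(1/\ve)+C\sum_{k\ge0}2^{-k}\ve^{-2}+C\sum_{k\ge0}2^{-k/3}\le C\ve^{-2}.$$
If $T_\ve>\exp(C\ve^{-2})$, then $E$ would be unbounded on a compact subinterval of $[0,T_\ve)$, which is impossible. This proves Theorem \ref{T2} (ii). \qed

\end{document}
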